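# A MONOTONICITY APPROACH TO NON-UNIQUENESS FOR THE $p$-LAPLACE SYSTEM WITH INTEGRABLE DATA

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Dirichlet problem for the $p$-Laplace system with an integrable right-hand side, and the solutions obtained by approximating the datum with smooth functions. For a single equation such solutions are known to be unique. We prove that, for two or more components, uniqueness fails whenever $1<p<n$ and $p\ne2$. The datum can be taken in $L^m$ for some $m>1$ and smooth except at one point, and it admits a continuum of solutions. The proof rests on the construction of special test functions and on the monotonicity of the operator.

## Introduction

This paper answers, in the negative, the uniqueness question for the $p$-Laplace system with integrable data.

Let $\Omega$ be a bounded open subset of $\mathbb R^n$, $n\ge2$, let $1<p<\infty$, and put $A(F)=|F|^{p-2}F$ for $N\times n$ matrices $F$. For $u:\Omega\to\mathbb R^N$ we consider the problem
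$$-\operatorname{div}A(\nabla u)=f\quad\text{in }\Omega,\tag{0.1}$$
$$u=0\quad\text{on }\partial\Omega.\tag{0.2}$$
The operator satisfies the monotonicity inequality
$$\big(A(F+G)-A(F)\big):G\ \ge\ c\,(|F|+|G|)^{p-2}|G|^2,\qquad c=c(p)>0,\tag{0.3}$$
and for bounded $f$ there is exactly one weak solution in $W^{1,p}_0(\Omega;\mathbb R^N)$. If $f$ is only integrable, one approximates it by smooth functions and passes to the limit [2]. The question is whether the limit depends on the approximation.

For $N=1$ it does not [1, 6] (see [16] for further references). The proof uses a truncation of the difference of two solutions as a test function, and for $N\ge2$ the resulting integrand has no sign. For systems, limit solutions were constructed in [9, 11], and their regularity was studied in [4, 13]. Uniqueness was proved in [10] for $p=n$, and in [3] for a class of asymptotically linear systems. As far as we know, the case $1<p<n$, $p\ne2$, has remained open. The examples of Serrin [17] and of Colombo and Tione [5] do not decide it, because they concern distributional solutions which are not limits of approximations.

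We show that uniqueness fails for all these values of $p$, in every dimension, already for $N=2$.

The method has points in common with the work of Dal Maso and Skrypnik [7] on perforated domains. Instead of expanding the unknown solutions, they use local potentials to build correctors which do not depend on those solutions. A Convergence Theorem shows that the fluxes of the correctors disappear against weakly null sequences, and the resulting test functions are then inserted in the monotonicity inequality. Both steps have analogues here. Theorem 1.1 is a statement of the same type for the linearized system, with potentials given by one-dimensional problems. In Section 6 we insert in (0.3) test functions adapted to a shrinking hole. This controls the approximate solutions although their energies are unbounded.

The test functions come from a self-similar map whose linearized system has a solution of infinite energy that is less singular than the map itself. This is a phenomenon of the kind found by De Giorgi [8] for linear systems. Here, however, the coefficients must be generated by a gradient with prescribed growth, and the coupling $p-2$ may be arbitrarily small. We overcome this by means of two families of oscillations, which produce a Jacobian term that is large compared with the diffusion in one angular direction. The lamination formula and the use of oscillating test functions for linear operators go back to Murat and Tartar [15] (see also [14]). The idea of obtaining a second solution from a singular one by a correction of finite energy goes back to Serrin's example [17].

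## 1. Statement of the results

Let $f\in L^1(\Omega;\mathbb R^N)$. A measurable map $u$ is an *approximable solution* of (0.1), (0.2) if there are $f_j\in C_0^\infty(\Omega;\mathbb R^N)$, converging to $f$ in $L^1$, such that the corresponding weak solutions $u_j$ converge to $u$ in measure.

From now on
$$1<p<n,\qquad p\ne2,\qquad N\ge2,$$
and we regard $\mathbb R^2$ as a subspace of $\mathbb R^N$.

Near the origin we use the variables $x=e^{-t}\omega$, with $\xi=(t,\omega)\in\mathcal C=\mathbb R\times S^{n-1}$. We write $\nabla$ for the gradient in $\mathbb R^n$ and $D$ for the gradient on $\mathcal C$ with the product metric. For $\varphi$ supported away from the origin,
$$\int A(\nabla u):\nabla\varphi\,dx=\int_{\mathcal C}e^{-(n-p)t}A(Du):D\varphi\,d\xi.\tag{1.1}$$
Functions which are $2\pi$-periodic in $t$ are regarded as functions on $\mathcal M=(\mathbb R/2\pi\mathbb Z)\times S^{n-1}$. For $\beta\in\mathbb C$ we put
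$$D_\beta Z=(\partial_tZ+\beta Z,\nabla_\omega Z),$$
so that $D(e^{\beta t}Z)=e^{\beta t}D_\beta Z$. We also set
$$s_0=\frac{n-p}{p-1},\qquad \Lambda=n-p-s(p-2)\quad\text{for }0<s<s_0.\tag{1.2}$$
Then $\Lambda>s$, and $\Lambda\to s_0$ as $s\to s_0$.

By a *tensor field* we mean a smooth field $T$ on $\mathcal M$ of symmetric positive definite operators acting on the gradients of $\mathbb R^2$-valued maps. If $\tilde u\in C^\infty(\mathcal M;\mathbb R^2)$ and $D_s\tilde u$ never vanishes, then $T=A'(D_s\tilde u)$ is a tensor field, since
$$A'(F)W:W=|F|^{p-2}\Big(|W|^2+(p-2)\frac{(F:W)^2}{|F|^2}\Big).\tag{1.3}$$
The linearization of (1.1) at $e^{st}\tilde u$ is the system
$$\int_{\mathcal C}e^{-\Lambda t}\,T\,Dw:D\varphi\,d\xi=0\qquad\text{for all }\varphi\in C_0^\infty(\mathcal C;\mathbb R^2).\tag{1.4}$$

For a tensor field $T$ we define the operator $L_T(\beta)$, from $H^1(\mathcal M;\mathbb C^2)$ to its dual, by
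$$\langle L_T(\beta)Z,\Phi\rangle=\int_{\mathcal M}T\,D_\beta Z:D_{\Lambda-\beta}\Phi\,d\xi.\tag{1.5}$$
All products here are complex bilinear. If $L_T(\beta)Z=0$, then $e^{\beta t}Z$ solves (1.4). Let $\Sigma(T)$ be the set of all $\beta$ for which $L_T(\beta)$ is not invertible.

We shall use sequences of tensor fields of the following form.

**Condition A.** *There are an open set $O\subset\mathcal M$, a smooth map $\theta:O\to\mathbb R/2\pi\mathbb Z$ with $D\theta\neq0$, and tensor fields $\hat T(\xi,y)$, smooth in $(\xi,y)$, $2\pi$-periodic in $y$, and independent of $y$ for $\xi$ outside a compact subset of $O$, such that*
$$\lim_{j\to\infty}\ \sup_{\xi\in\mathcal M}\big|T_j(\xi)-\hat T(\xi,j\theta(\xi))\big|=0 .$$

Let $\langle\cdot\rangle$ denote the mean value in $y$. The *laminate* $T_0$ of $\hat T$ is equal to $\hat T$ outside $O$, and in $O$ it is defined by
$$T_0W:W=\min_\zeta\big\langle\hat T\,(W+\zeta'(y)\otimes D\theta):(W+\zeta'(y)\otimes D\theta)\big\rangle,\tag{1.6}$$
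where $\zeta$ runs over the $2\pi$-periodic maps from $\mathbb R$ to $\mathbb R^2$.

**Theorem 1.1 (Convergence Theorem).** *Assume Condition A, and let $\beta\in\mathbb C$ and $Z\in C^\infty(\mathcal M;\mathbb C^2)$. Then there are smooth maps $Z_j$, bounded in $H^1$ and converging uniformly to $Z$, such that*
$$\lim_{j\to\infty}\int_{\mathcal M}\big(T_jD_\beta Z_j-T_0D_\beta Z\big):D_{\Lambda-\beta}\Phi_j\,d\xi=0\tag{1.7}$$
*for every bounded sequence $\Phi_j$ in $H^1(\mathcal M;\mathbb C^2)$.*

The next condition provides a solution of (1.4) which has infinite energy but grows more slowly than $e^{st}$.

**Condition B.** *The set $\Sigma(T)$ contains a point $\beta$ with $\Lambda/2<\operatorname{Re}\beta<s$.*

**Theorem 1.2.** *There exist $s\in(0,s_0)$ and $\tilde u\in C^\infty(\mathcal M;\mathbb R^2)$ such that $D_s\tilde u$ never vanishes and $T=A'(D_s\tilde u)$ satisfies Condition B.*

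With these $s$ and $\tilde u$ we define, for $x\ne0$,
$$u_*(x)=e^{st}\tilde u(t,\omega),\qquad f_*=-\operatorname{div}A(\nabla u_*).$$
The map $f_*$ is smooth outside the origin, and
$$|f_*(x)|\le C|x|^{-n/m_0},\qquad m_0=\frac n{s(p-1)+p}>1.\tag{1.8}$$

Our main theorem is proved in Section 6.

**Theorem 1.3.** *Suppose that $0\in\Omega$. Let $f:\Omega\setminus\{0\}\to\mathbb R^N$ be smooth, equal to zero outside a compact subset of $\Omega$, and equal to $f_*$ near the origin. Then $f\in L^m$ for $1\le m<m_0$, and problem (0.1), (0.2) has a family $u^\sigma$, $|\sigma|<\sigma_0$, of pairwise distinct approximable solutions.*

*For each $\sigma$ the approximations can be chosen so that:*

*(a) $f_j=f$ outside balls shrinking to the origin, and $f_j\to f$ in $L^m$ for $1\le m<m_0$;*

*(b) $u_j\to u^\sigma$ in $W^{1,p}$ outside every ball centred at the origin;*

*(c) $\int_\Omega|\nabla u_j-\nabla u^\sigma|^q\,dx\to0$ for $q=n(p-1)/(n-1)$.*

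*Moreover, each $u^\sigma$ satisfies (0.1) in the sense of distributions in $\Omega$.*

Here $\nabla u^\sigma$ is the gradient in $\Omega\setminus\{0\}$. If $p\ge2-1/n$, then $q\geq1$ and (c) is strong convergence in $W_0^{1,q}(\Omega;\mathbb R^N)$.

**Corollary 1.4.** *Let $\Omega$ be any nonempty bounded open set, and let $1\le m<m_0$. The data with a continuum of approximable solutions are dense in $L^m(\Omega;\mathbb R^N)$. The solution operator, defined on $C_0^\infty(\Omega;\mathbb R^N)$, has no extension to $L^m$ which is continuous with values in the space of measurable maps, endowed with convergence in measure.*

**Remark 1.5.** None of the restrictions on $N$ and $p$ can be removed. Approximable solutions are unique for $N=1$ [1, 6], and hence for $p=2$, when the system decouples. They are unique for $p>n$, since then $L^1\subset W^{-1,p'}$. For $p=n$ and smooth $\Omega$, uniqueness follows from [10].

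**Remark 1.6.** Uniqueness holds for data in $L^m$ with $m\ge np/(np-n+p)$, because these belong to $W^{-1,p'}$. We do not claim that $m_0$ is optimal, and we leave open the exponents between $m_0$ and this value.

## 2. Estimates for the linearized operators

Below, $C$ stands for positive constants which may change from line to line. They never depend on the index of the sequence under consideration.

**Lemma 2.1.** *Let $T$ be a tensor field. Then $\Sigma(T)$ has no accumulation point in $\mathbb C$ and is invariant under $\beta\mapsto\beta+i$. For $\beta\in\Sigma(T)$ the kernel of $L_T(\beta)$ is nontrivial and consists of smooth maps. Moreover,*
$$\langle L_T(\beta)Z,\Phi\rangle=\langle L_T(\Lambda-\beta)\Phi,Z\rangle,\tag{2.1}$$
$$\|Z\|_{H^1}^2\le C\big(|\langle L_T(\beta)Z,\bar Z\rangle|+\|Z\|_{L^2}^2\big),\tag{2.2}$$
*where $C$ depends only on $\Lambda$, on a bound for $|\beta|$, and on the ellipticity bounds of $T$.*

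**Proof.** Identity (2.1) follows from the symmetry of $T$, and (2.2) from ellipticity and Young's inequality. By periodicity in $t$,
$$\langle L_T(\Lambda/2)Z,\bar Z\rangle\ge\frac1C\int_{\mathcal M}|D_{\Lambda/2}Z|^2d\xi=\frac1C\int_{\mathcal M}\Big(|DZ|^2+\frac{\Lambda^2}4|Z|^2\Big)d\xi.\tag{2.3}$$
Hence $L_T(\Lambda/2)$ is invertible. The difference $L_T(\beta)-L_T(\Lambda/2)$ is compact and holomorphic in $\beta$, so the analytic Fredholm theorem applies. The elements of the kernel are smooth by elliptic regularity. The invariance of $\Sigma(T)$ follows on replacing $Z,\Phi$ by $e^{it}Z,e^{-it}\Phi$. ∎

In particular, every bounded interval contains only finitely many real parts of points of $\Sigma(T)$. The next lemma is a standard consequence of Floquet theory (see [12]).

**Lemma 2.2.** *Suppose that the line $\operatorname{Re}\beta=\gamma$ does not meet $\Sigma(T)$, and let $\nu\ge0$ be an integer. For every matrix field $G\in H^\nu(\mathcal C)$ there is a unique $z\in H^{\nu+1}(\mathcal C;\mathbb R^2)$ such that*
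$$\int_{\mathcal C}(TD_\gamma z+G):D_{\Lambda-\gamma}\Phi\,d\xi=0\qquad\text{for all }\Phi\in H^1(\mathcal C;\mathbb R^2).\tag{2.4}$$
*It satisfies $\|z\|_{H^{\nu+1}}\le C\|G\|_{H^\nu}$.*

**Proof.** Consider the transform
$$z^\kappa(t,\omega)=\sum_{j\in\mathbb Z}e^{-i\kappa(t+2\pi j)}z(t+2\pi j,\omega),\qquad0<\kappa<1.$$
It is unitary from $L^2(\mathcal C)$ onto $L^2((0,1);L^2(\mathcal M))$. It commutes with periodic coefficients and transforms $D_\gamma$ into $D_{\gamma+i\kappa}$. Thus (2.4) is equivalent to
$$\langle L_T(\gamma+i\kappa)z^\kappa,\Phi\rangle=-\int_{\mathcal M}G^\kappa:D_{\Lambda-\gamma-i\kappa}\Phi\,d\xi$$
for almost every $\kappa$ and all $\Phi\in H^1(\mathcal M;\mathbb C^2)$. The operators $L_T(\gamma+i\kappa)^{-1}$ are uniformly bounded for $0\le\kappa\le1$. This gives existence, uniqueness and the estimate for $\nu=0$; the solution is real by uniqueness. For $\nu>0$ we apply the interior elliptic estimates on each period and sum their squares. ∎

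## 3. Proof of the Convergence Theorem

We first describe the potentials. For $\xi\in O$, the Euler equation of (1.6) says that the vector
$$a=\big(\hat T(W+\zeta'\otimes D\theta)\big)D\theta$$
does not depend on $y$. The linear map $K_0v=(\hat T(v\otimes D\theta))D\theta$ is symmetric and positive definite on $\mathbb R^2$. Therefore
$$\zeta'=K_0^{-1}\big(a-(\hat TW)D\theta\big),$$
and $a$ is determined by $\langle\zeta'\rangle=0$. We normalize $\zeta$ by $\langle\zeta\rangle=0$. Then $\zeta$ is linear in $W$, is smooth in $(\xi,y)$, and vanishes where $\hat T$ is independent of $y$. Furthermore,
$$T_0W=\big\langle\hat T(W+\zeta'\otimes D\theta)\big\rangle.\tag{3.1}$$
In particular, $T_0$ is a tensor field. We extend these formulas to complex $W$ by linearity.

To compute laminates, split $W$ into its normal part $V=W D\theta/|D\theta|$ and its tangential part $W'$, and write
$$\hat TW:W=K(V+BW')\cdot(V+BW')+EW':W'.\tag{3.2}$$
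As $\zeta$ varies, $V+|D\theta|\zeta'+BW'$ runs over all periodic maps with mean value $V+\langle B\rangle W'$. Hence $T_0$ has the form (3.2) with coefficients
$$\langle K^{-1}\rangle^{-1},\qquad\langle B\rangle,\qquad\langle E\rangle.\tag{3.3}$$

**Proof of Theorem 1.1.** Let $\zeta(\xi,y)$ be the potential corresponding to $W=D_\beta Z(\xi)$, and put
$$Z_j(\xi)=Z(\xi)+\frac1j\,\zeta(\xi,j\theta(\xi)),\qquad S=\hat T(W+\partial_y\zeta\otimes D\theta)-T_0W.$$
The maps $Z_j$ are bounded in $C^1$ and converge uniformly to $Z$. By Condition A,
$$T_jD_\beta Z_j-T_0D_\beta Z=S(\xi,j\theta)+o(1)\quad\text{uniformly on }\mathcal M.\tag{3.4}$$

The field $S$ vanishes outside a compact subset of $O$, and $\langle S\rangle=0$ by (3.1). The vector $S\,D\theta$ is independent of $y$ and has mean value zero, so $S\,D\theta=0$. Consequently the divergence of $S(\xi,j\theta)$ contains no term of order $j$. Integration by parts gives
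$$\int_{\mathcal M}S(\xi,j\theta):D_{\Lambda-\beta}\Phi\,d\xi=\int_{\mathcal M}S_1(\xi,j\theta)\cdot\Phi\,d\xi,$$
where $S_1$ is smooth, is compactly supported in $O$, and satisfies $\langle S_1\rangle=0$.

Write $S_1=\partial_yS_2$, with $S_2$ periodic and $\langle S_2\rangle=0$. Then
$$S_1(\xi,j\theta)=\frac1j\,D\big[S_2(\xi,j\theta)\big]\frac{D\theta}{|D\theta|^2}+O\Big(\frac1j\Big).$$
A second integration by parts bounds the last integral by $Cj^{-1}\|\Phi\|_{H^1}$. Together with (3.4), this proves (1.7). ∎

**Lemma 3.1.** *Assume Condition A. If $T_0$ satisfies Condition B, then so does $T_j$ for all large $j$.*

**Proof.** Write $L_j=L_{T_j}$ and $L_0=L_{T_0}$. Choose a closed disc contained in the strip $\Lambda/2<\operatorname{Re}\beta<s$, centred at a point $\beta_0\in\Sigma(T_0)$, whose boundary $\Gamma$ does not meet $\Sigma(T_0)$. We claim that, for large $j$,
$$\|Z\|_{H^1}\le C\|L_j(\beta)Z\|\qquad\text{for all }\beta\in\Gamma,\ Z\in H^1(\mathcal M;\mathbb C^2).\tag{3.5}$$

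Otherwise, along a subsequence, there are $\beta_j\to\beta\in\Gamma$ and $Y_j$ with $\|Y_j\|_{H^1}=1$ and $L_j(\beta_j)Y_j\to0$. Then also $L_j(\beta)Y_j\to0$, and we may assume that $Y_j\rightharpoonup Y$ in $H^1$.

Given a smooth $\Phi$, let $\Phi_j$ be the maps provided by Theorem 1.1 for the exponent $\Lambda-\beta$. By (2.1) and (1.7),
$$0=\lim_{j}\langle L_j(\beta)Y_j,\Phi_j\rangle=\lim_j\langle L_0(\Lambda-\beta)\Phi,Y_j\rangle=\langle L_0(\beta)Y,\Phi\rangle .$$
Hence $Y=0$, and $Y_j\to0$ in $L^2$. Now (2.2) gives $\|Y_j\|_{H^1}\to0$, a contradiction. This proves (3.5).

Suppose that, for infinitely many $j$, the operator $L_j(\beta)$ is invertible on the whole disc. The maximum principle for the holomorphic function $L_j(\beta)^{-1}$ then extends (3.5) to $\beta=\beta_0$. Let $Z\ne0$ belong to the kernel of $L_0(\beta_0)$, and let $Z_j$ be given by Theorem 1.1. By (1.7), $\|L_j(\beta_0)Z_j\|\to0$. Thus $Z_j\to0$ in $H^1$ along a subsequence, which contradicts the uniform convergence $Z_j\to Z$. ∎

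## 4. Construction of the oscillating map

On $S^{n-1}$ we write $\omega_1=r\cos\vartheta$, $\omega_2=r\sin\vartheta$; for $n=2$ we have $r=1$. Where $r>0$, the field $X=rD\vartheta$ has unit length and acts on functions as $r^{-1}\partial_\vartheta$.

We split a gradient $W$ into three parts $(P,Q,R)$. Here $P\in\mathbb R^2$ is its component in the direction $\partial_t$, $Q\in\mathbb R^2$ is its component in the direction $X$, and $R$ is the remainder, which is absent for $n=2$. The rotation of $\mathbb R^2$ by $\pi/2$ is denoted by $J$.

Let $\rho(\tau)>0$ and $\eta(\tau,y)$ be smooth scalar functions, both $\pi/2$-periodic in $\tau$. Assume that $\eta$ is $2\pi$-periodic in $y$ and that $\langle\eta\rangle=0$. We denote the mean value in $\tau$ by $[\,\cdot\,]$ and put
$$\phi(\tau)=\frac1{[\rho]}\int_0^\tau\rho(\tau')\,d\tau',\qquad \mathbf e(\tau)=(\cos\phi(\tau),\sin\phi(\tau)).$$
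Then
$$[\rho]\,\mathbf e'=\rho J\mathbf e,\qquad\mathbf e(\tau+\pi/2)=J\mathbf e(\tau).\tag{4.1}$$

Consider the matrix
$$F=\rho\,J\mathbf e\otimes\partial_t+\eta\,\mathbf e\otimes X.\tag{4.2}$$
We laminate $A'(F)$ first with respect to $y$, in the direction $X$, and then with respect to $\tau$, in the direction $\partial_t$.

Write $P=P_1\mathbf e+P_2J\mathbf e$ and $Q=Q_1\mathbf e+Q_2J\mathbf e$. Since $F:W=\rho P_2+\eta Q_1$, completing the square in (1.3) gives
$$A'(F)W:W=a\,(P_1^2+Q_2^2+|R|^2)+a_1(Q_1+gP_2)^2+a_2P_2^2,$$
where
$$a=(\rho^2+\eta^2)^{\frac{p-2}2},\qquad a_1=a\,\frac{\rho^2+(p-1)\eta^2}{\rho^2+\eta^2},\qquad a_2=\frac{(p-1)a^2}{a_1},$$
$$g=\frac{(p-2)\rho\eta}{\rho^2+(p-1)\eta^2}.$$
The ratios $a_1/a$ and $a_2/a$ lie between $\min\{1,p-1\}$ and $\max\{1,p-1\}$.

By (3.3), the first laminate is
$$\langle a\rangle(P_1^2+|R|^2)+\frac{Q_2^2}{\langle1/a\rangle}+\frac{(Q_1+\langle g\rangle P_2)^2}{\langle1/a_1\rangle}+\langle a_2\rangle P_2^2.\tag{4.3}$$
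The sum of the last two terms equals $a_3(P_2+g_1Q_1)^2+a_4Q_1^2$, with
$$a_3=\langle a_2\rangle+\frac{\langle g\rangle^2}{\langle1/a_1\rangle},\qquad g_1=\frac{\langle g\rangle}{a_3\langle1/a_1\rangle},\qquad a_4=\frac{\langle a_2\rangle}{a_3\langle1/a_1\rangle}.$$
Thus (4.3) has the form (3.2) with normal part $P$ and
$$K=\langle a\rangle\,\mathbf e\otimes\mathbf e+a_3\,J\mathbf e\otimes J\mathbf e,\qquad BW'=g_1(J\mathbf e\otimes\mathbf e)Q.$$

The scalar coefficients are $\pi/2$-periodic in $\tau$. We apply (3.3) again, using (4.1) and the identities
$$\mathbf e\otimes\mathbf e+J\mathbf e\otimes J\mathbf e=I,\qquad J\mathbf e\otimes\mathbf e-\mathbf e\otimes J\mathbf e=J.$$
The second laminate is
$$\alpha|P+bJQ|^2+d|Q|^2+d'|R|^2,\tag{4.4}$$
where
$$\frac1\alpha=\frac12\Big[\frac1{\langle a\rangle}+\frac1{a_3}\Big],\qquad b=\frac12[g_1],\qquad d=\frac12\Big[a_4+\frac1{\langle1/a\rangle}\Big],\qquad d'=[\langle a\rangle].\tag{4.5}$$
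If $\eta=0$, then $b=0$ and $d=d'$.

**Lemma 4.1.** *The functions $\rho$ and $\eta$ can be chosen so that*
$$|b|\,(s_0-|b|)>d/\alpha.\tag{4.6}$$

**Proof.** We first use step functions, for which (4.5) still makes sense. They depend on two parameters $0<\delta<1$ and $H>1$.

On a fraction $\delta$ of each period in $\tau$ we take $\rho=1$. There we take $\eta=1$ on two thirds of the period in $y$, and $\eta=-2$ on the remaining third. For these values of $\tau$,
$$\langle g\rangle=\frac{2(p-2)}3\Big(\frac1p-\frac1{4p-3}\Big)=\frac{2(p-1)(p-2)}{p(4p-3)}\ne0.\tag{4.7}$$

For the other values of $\tau$ we take $\rho=1/H$. There we take $\eta=0$ on one half of the period in $y$, and $\eta=H$, $\eta=-H$ on one quarter each. Then $\langle g\rangle=0$, so that
$$g_1=0,\qquad a_3=\langle a_2\rangle,\qquad a_4=1/\langle1/a_1\rangle .$$
The function $a$ takes the values $H^{2-p}$ and $(H^2+H^{-2})^{(p-2)/2}$, each on one half of the period. As $H\to\infty$, one of these values tends to zero and the other to infinity. Hence $\langle a\rangle$ and $a_3$ tend to infinity, while $a_4$ and $1/\langle1/a\rangle$ tend to zero.

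It follows that
$$b=\delta b_0,\qquad\lim_{H\to\infty}\frac1\alpha=\frac\delta{\alpha_0},\qquad\lim_{H\to\infty}d=\delta d_0,$$
where $\alpha_0>0$, $d_0>0$ and $b_0$ depend only on $p$. By (4.7), $b_0\ne0$. We fix $\delta$ so small that
$$\delta|b_0|\,(s_0-\delta|b_0|)>\delta^2d_0/\alpha_0,$$
and then $H$ so large that (4.6) holds.

Finally we mollify $\rho$ and $\eta$. This preserves their periods, their bounds, and the condition $\langle\eta\rangle=0$. By dominated convergence, (4.6) remains true if the mollification is fine enough. ∎

We fix these $\rho$ and $\eta$. As $s\to s_0$ we have $\Lambda\to s_0$ and $\Lambda-s\to0$. By (4.6) we can therefore fix $s<s_0$ such that $s>\Lambda/2$ and
$$\alpha\,(s-|b|)(\Lambda-s-|b|)+d<0.\tag{4.8}$$

Let $\chi(r)$ be a smooth function, equal to $0$ for $r\le1/3$ and to $1$ for $r\ge2/3$. From now on $\alpha,b,d,d'$ denote the functions of $r$ obtained from (4.5) with $\chi(r)\eta$ in place of $\eta$. Thus (4.8) holds at $r=1$. For a constant $M>0$ we put $\lambda=e^{Mr^2}$ and define
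$$T_0W:W=\lambda\big(\alpha|P+bJQ|^2+d|Q|^2+d'|R|^2\big).\tag{4.9}$$
For $r\le1/3$ we have $b=0$ and $d=d'$. Hence $T_0$ is a tensor field on the whole of $\mathcal M$.

**Lemma 4.2.** *If $M$ is large enough, then $T_0$ satisfies Condition B.*

**Proof.** Let $Z,\Phi\in H^1(S^{n-1};\mathbb R^2)$ be regarded as maps independent of $t$. The coefficients in (4.9) do not depend on $\vartheta$, and $J$ is skew-symmetric. Integration by parts in $\vartheta$ therefore gives
$$\int_{S^{n-1}}\lambda\alpha b\,Z\cdot JX\Phi\,d\omega=\int_{S^{n-1}}\lambda\alpha b\,\Phi\cdot JXZ\,d\omega.$$
It follows that, for real $\beta$,
$$\frac1{2\pi}\langle L_{T_0}(\beta)Z,\Phi\rangle=\beta(\Lambda-\beta)\int_{S^{n-1}}\lambda\alpha\,Z\cdot\Phi\,d\omega+\mathcal E(Z,\Phi),\tag{4.10}$$
where
$$\mathcal E(Z,\Phi)=\int_{S^{n-1}}\lambda\big(\Lambda\alpha b\,\Phi\cdot JXZ+(\alpha b^2+d)XZ\cdot X\Phi+d'R_Z:R_\Phi\big)\,d\omega$$
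and $R_Z$ is the part $R$ of $DZ$. The form $\mathcal E$ is symmetric and independent of $\beta$.

Let $-\kappa$ be the minimum of $\mathcal E(Z,Z)$ under the constraint $\int\lambda\alpha|Z|^2d\omega=1$. It is attained, by Rellich's theorem. By (2.3), $\kappa<\Lambda^2/4$.

Now take $Z=(\omega_1,\pm\omega_2)$, where $\pm$ is the sign of $b(1)$. Then
$$|Z|=r,\qquad JXZ=\mp Z/r,\qquad|XZ|=1,\qquad|R_Z|^2=1-r^2.$$
For $\Phi=Z$ and $\beta=s$, expression (4.10) equals
$$\int_{S^{n-1}}e^{Mr^2}\Big(\alpha\,(sr\mp b)\big((\Lambda-s)r\mp b\big)+d+d'(1-r^2)\Big)\,d\omega.$$
The function in the large parentheses is continuous in $r$ and independent of $M$. It is negative at $r=1$, by (4.8). Hence the integral is negative for large $M$, and so $\kappa>s(\Lambda-s)$.

Consequently there is $\beta\in(\Lambda/2,s)$ with $\beta(\Lambda-\beta)=\kappa$. For this $\beta$ and a minimizer $Z$, expression (4.10) vanishes for all $\Phi$ independent of $t$. Since $T_0$ and $Z$ do not depend on $t$, the value of $\langle L_{T_0}(\beta)Z,\Phi\rangle$ for a general $\Phi$ depends only on the mean value of $\Phi$ in $t$. Thus $L_{T_0}(\beta)Z=0$. ∎

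**Proof of Theorem 1.2.** Fix $M$ as in Lemma 4.2, and put
$$\mu=\lambda^{1/(p-2)},\qquad\Psi(\tau,y)=\int_0^y\eta(\tau,y')\,dy'.$$
For positive integers $k,l$ define a smooth map on $\mathcal M$ by
$$\tilde u_{k,l}=\mu\Big(\frac{[\rho]}k+\frac{r\chi(r)}l\,\Psi(kt,l\vartheta)\Big)\mathbf e(kt).$$
By (4.1), uniformly on $\mathcal M$,
$$D_s\tilde u_{k,l}=F_1(\omega,kt,l\vartheta)+\frac1k F_2(\omega,kt)+O(k/l),\tag{4.11}$$
where
$$F_1=\mu\big(\rho J\mathbf e\otimes\partial_t+\chi\eta\,\mathbf e\otimes X\big),\qquad F_2=[\rho]\,\mathbf e\otimes(s\mu\,\partial_t+\nabla_\omega\mu).$$
Note that $|F_1|\ge\mu\rho$ is bounded away from zero.

Let $T^1(\omega,\tau)$ be the laminate of $A'(F_1)$ with respect to $y$, for $\theta=\vartheta$. Since $A'(\mu F)=\lambda A'(F)$, the computation (4.3)–(4.5) shows that the laminate of $T^1$ with respect to $\tau$, for $\theta=t$, is $T_0$.

For large $k$ put
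$$\hat T_k(\xi,y)=A'\big(F_1(\omega,kt,y)+k^{-1}F_2(\omega,kt)\big),$$
and let $T_k^1$ be its laminate for $\theta=\vartheta$. As a quadratic form, $\hat T_k$ lies between $(1-C/k)A'(F_1)$ and $(1+C/k)A'(F_1)$. Formula (1.6) then gives
$$T^1_k(\xi)=T^1(\omega,kt)+O(1/k).$$
Thus the sequence $T_k^1$ satisfies Condition A with $\theta=t$, and its laminate is $T_0$. By Lemmas 3.1 and 4.2 we can fix $k$ such that $T_k^1$ satisfies Condition B.

For this $k$ and large $l$, formula (4.11) shows that $D_s\tilde u_{k,l}$ never vanishes. It also shows that the sequence $A'(D_s\tilde u_{k,l})$, indexed by $l$, satisfies Condition A with $\theta=\vartheta$, $O=\{r>0\}$ and $\hat T=\hat T_k$. A second application of Lemma 3.1 proves the theorem with $\tilde u=\tilde u_{k,l}$ and $l$ large. ∎

## 5. Construction and properties of the test functions

Let $s$, $\tilde u$, $T$, $u_*$ and $f_*$ be as in Section 1. We write $B_\varepsilon$ for the ball with centre $0$ and radius $\varepsilon$. The first step is to pass from the linearized system to the nonlinear one.

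**Lemma 5.1.** *There exist $\beta_*<s$, $\sigma_0>0$, and smooth maps $v^\sigma:B_{1/e}\setminus\{0\}\to\mathbb R^2$, $|\sigma|<\sigma_0$, such that*
$$-\operatorname{div}A(\nabla v^\sigma)=f_*\quad\text{in }B_{1/e}\setminus\{0\},\tag{5.1}$$
$$|\nabla^i(v^\sigma-u_*)|\le C|x|^{-\beta_*-i},\qquad i=0,1,2,\tag{5.2}$$
$$C^{-1}|x|^{-s-1}\le|\nabla v^\sigma|\le C|x|^{-s-1}.\tag{5.3}$$
*If $\sigma\ne\sigma'$, then for every $\varepsilon\in(0,1/e)$*
$$\int_{B_\varepsilon}|x|^{-(s+1)(p-2)}\,|\nabla v^\sigma-\nabla v^{\sigma'}|^2\,dx=\infty.\tag{5.4}$$

**Proof.** Let $\beta\in\Sigma(T)$ be given by Condition B, put $\beta_*=\operatorname{Re}\beta$, and let $Z\ne0$ belong to the kernel of $L_T(\beta)$. On $\mathcal C_j=(2\pi j,2\pi j+2\pi)\times S^{n-1}$, the $L^2$ norm of $D(e^{\beta t}Z)$ is a fixed positive multiple of $e^{2\pi\beta_*j}$. Hence either the real or the imaginary part of $e^{\beta t}Z$ is a real solution $w$ of (1.4) such that
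$$\limsup_{j\to\infty}\,e^{-2\pi\beta_*j}\|Dw\|_{L^2(\mathcal C_j)}>0.\tag{5.5}$$
All derivatives of $w$ are $O(e^{\beta_*t})$.

By Lemma 2.1 we can choose $\gamma$ with
$$2\beta_*-s<\gamma<\beta_*\tag{5.6}$$
such that the line $\operatorname{Re}\beta=\gamma$ does not meet $\Sigma(T)$. Fix an integer $\nu>n/2+2$. Then $H^\nu(\mathcal C)$ is an algebra, and its elements have bounded continuous derivatives up to the second order.

We look for a solution of the form
$$v=u_*+W,\qquad W=\sigma w+e^{\gamma t}z,\qquad z\in H^{\nu+1}(\mathcal C;\mathbb R^2).$$
Put $F=D_s\tilde u$. For $|Y|\le\frac12\min|F|$, Taylor's formula gives
$$A(F+Y)-A(F)=TY+\mathcal R(\xi,Y)(Y,Y),$$
where $\mathcal R$ is a bilinear map, smooth in $(\xi,Y)$ and periodic in $t$. By (1.1) and (1.2), equation (5.1) is equivalent to
$$\int_{\mathcal C}e^{-\Lambda t}\Big(T\,DW+e^{-st}\mathcal R(\xi,e^{-st}DW)(DW,DW)\Big):D\varphi\,d\xi=0\tag{5.7}$$
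for all $\varphi$ with compact support in $\{t>1\}$.

Let $\psi(t)$ be smooth, equal to $0$ for $t\le0$ and to $1$ for $t\ge1$. Define
$$Y_1=\psi e^{-st}DW,\qquad Y_2=\psi e^{-(s+\gamma)t/2}DW,\qquad G(\sigma,z)=\mathcal R(\xi,Y_1)(Y_2,Y_2).$$
By (5.6), $\gamma<\beta_*<(s+\gamma)/2<s$. Therefore $Y_1$ and $Y_2$ are bounded linear functions of $(\sigma,z)\in\mathbb R\times H^{\nu+1}$ with values in $H^\nu$. The product and composition estimates in $H^\nu$ give, for small arguments,
$$\|G(\sigma,z)\|_{H^\nu}\le C\big(|\sigma|+\|z\|_{H^{\nu+1}}\big)^2,$$
$$\|G(\sigma,z)-G(\sigma,z')\|_{H^\nu}\le C\big(|\sigma|+\|z\|_{H^{\nu+1}}+\|z'\|_{H^{\nu+1}}\big)\|z-z'\|_{H^{\nu+1}}.$$

By Lemma 2.2 and the contraction principle, for $|\sigma|<\sigma_0$ there is a solution $z=z^\sigma$ of (2.4) with $G=G(\sigma,z)$ and $\|z^\sigma\|_{H^{\nu+1}}\le|\sigma|$. Taking $\Phi=e^{(\gamma-\Lambda)t}\varphi$ in (2.4) and using (1.4) for $w$, we obtain (5.7).

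Let $v^\sigma$ be the corresponding map. Since $z^\sigma$ has bounded derivatives up to the third order, (5.2) holds. If $\sigma_0$ is small, then $|Y_1|\le\frac12\min|F|$, which gives (5.3). The system (5.1) is therefore strongly elliptic along $v^\sigma$, and $v^\sigma$ is smooth by interior regularity.

In the variables $(t,\omega)$, the integral in (5.4) equals
$$\int_{\{t>-\log\varepsilon\}}e^{-\Lambda t}\,|Dv^\sigma-Dv^{\sigma'}|^2\,d\xi,$$
and
$$Dv^\sigma-Dv^{\sigma'}=(\sigma-\sigma')Dw+O(e^{\gamma t}).$$
Since $\gamma<\beta_*$ and $2\beta_*>\Lambda$, the integral diverges by (5.5). ∎

Next we remove the singularity by changing $v^\sigma$ inside a small hole. Put $\varepsilon_j=e^{-2\pi j}$.

**Lemma 5.2.** *Fix $|\sigma|<\sigma_0$. For all large $j$ there is a smooth map $v_j:B_{1/e}\to\mathbb R^2$ with nowhere vanishing gradient, equal to $v^\sigma$ for $|x|\ge\varepsilon_j$, such that*
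$$|\nabla v_j|\le C|x|^{-s-1},\qquad|\operatorname{div}A(\nabla v_j)|\le C|x|^{-n/m_0}.\tag{5.8}$$

**Proof.** We first construct a smooth map $U:\mathbb R^n\to\mathbb R^2$ with nowhere vanishing gradient and with $U=u_*$ for $|x|\ge1/2$. Let $U_0$ be any smooth map equal to $u_*$ for $|x|\ge1/4$. Let $\psi_1\in C_0^\infty(B_{1/2})$ be equal to one near $\overline{B}_{1/4}$. For a $2\times n$ matrix $E$ put
$$U=U_0+\psi_1Ex.$$
If $E$ is small, then $\nabla U\ne0$ for $|x|\ge1/4$. The set $\nabla U_0(\overline B_{1/4})$ has measure zero in $\mathbb R^{2n}$, so we can choose $-E$ outside it. Then $\nabla U\ne0$ in $\overline B_{1/4}$ as well.

Let $\psi_2$ be smooth, equal to $0$ near $\overline B_{1/2}$ and to $1$ for $|x|\ge1$. Define
$$v_j(x)=\varepsilon_j^{-s}U(x/\varepsilon_j)+\psi_2(x/\varepsilon_j)\big(v^\sigma(x)-u_*(x)\big).$$
The periodicity of $\tilde u$ gives $u_*(\varepsilon_jx)=\varepsilon_j^{-s}u_*(x)$. Hence $v_j=v^\sigma$ for $|x|\ge\varepsilon_j$, and in this region (5.8) follows from (1.8), (5.1) and (5.3).

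By (5.2) and $\beta_*<s$, the maps $\varepsilon_j^sv_j(\varepsilon_jx)$ converge to $U$ in $C^2(\overline B_1)$. For large $j$ we therefore have, in $B_{\varepsilon_j}$,
$$0<|\nabla v_j|\le C\varepsilon_j^{-s-1},\qquad|\operatorname{div}A(\nabla v_j)|\le C\varepsilon_j^{-s(p-1)-p}.$$
These bounds imply (5.8) in $B_{\varepsilon_j}$. ∎

## 6. Construction of the solutions of the boundary value problem

**Proof of Theorem 1.3.** Choose $\varepsilon_0<1/e$ such that $\overline B_{\varepsilon_0}\subset\Omega$ and $f=f_*$ in $B_{\varepsilon_0}\setminus\{0\}$. Fix $\sigma$, and let $v_j$ be given by Lemma 5.2. We consider only indices with $\varepsilon_j<\varepsilon_0/4$, and put
$$f_j=-\operatorname{div}A(\nabla v_j)\ \text{ in }B_{\varepsilon_0},\qquad f_j=f\ \text{ in }\Omega\setminus B_{\varepsilon_0}.$$
Then $f_j\in C_0^\infty(\Omega;\mathbb R^N)$ and $f_j=f$ outside $B_{\varepsilon_j}$. Assertion (a) follows from (5.8) by dominated convergence. Let $u_j$ be the weak solution with datum $f_j$, extended by zero outside $\Omega$.

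Let $\varphi_0\in C_0^\infty(B_{\varepsilon_0})$ be equal to one in $B_{\varepsilon_0/2}$, and let $\varphi_1\in C_0^\infty(B_{\varepsilon_0/2})$ be equal to one in $B_{\varepsilon_0/4}$. We use the test functions
$$h_j=\varphi_0v_j,$$
and we set
$$z_j=u_j-h_j,\qquad I_j=\int_\Omega(|\nabla h_j|+|\nabla z_j|)^{p-2}|\nabla z_j|^2\,dx.$$

Inequality (0.3) gives
$$cI_j\le\int_\Omega\big(A(\nabla u_j)-A(\nabla h_j)\big):\nabla z_j\,dx=\int_\Omega\big(f_j\cdot z_j-A(\nabla h_j):\nabla z_j\big)\,dx.\tag{6.1}$$
In $B_{\varepsilon_0/2}$ the map $h_j$ solves the system with datum $f_j$. We may therefore replace $z_j$ by $(1-\varphi_1)z_j$ in the last integral. Outside $B_{\varepsilon_0/4}$, the maps $f_j$ and $\nabla h_j$ are bounded and independent of $j$. Since $z_j=0$ outside $\Omega$, Poincaré's inequality in a large annulus yields
$$I_j\le C\int_{\Omega\setminus B_{\varepsilon_0/4}}|\nabla z_j|\,dx.\tag{6.2}$$

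Let $g_j$ be equal to $|\nabla z_j|$ where $|\nabla z_j|\ge|\nabla h_j|$, and to zero elsewhere. Then
$$|\nabla z_j|\le|\nabla h_j|+g_j,\qquad\|g_j\|_{L^p}^p\le CI_j.$$
Hence (6.2) gives $I_j\le C(1+I_j^{1/p})$. Using also (5.8), we obtain
$$I_j\le C,\qquad|\nabla u_j|\le C|x|^{-s-1}+g_j,\qquad\|g_j\|_{L^p}\le C.\tag{6.3}$$

By (6.3) and Poincaré's inequality, $u_j$ is bounded in $W^{1,p}(\mathbb R^n\setminus\overline B_\varepsilon)$ for every $\varepsilon>0$. After passing to a subsequence, $u_j$ converges to a map $u^\sigma$, weakly in each of these spaces and strongly in the corresponding $L^p$ spaces.

Let $\varphi\ge0$ be smooth, equal to zero near the origin and to one outside $B_\varepsilon$. Then $\varphi(u_j-u^\sigma)\in W_0^{1,p}(\Omega;\mathbb R^N)$. Using it as a test function we get, for large $j$,
$$\begin{aligned}
&\int_\Omega\varphi\big(A(\nabla u_j)-A(\nabla u^\sigma)\big):\nabla(u_j-u^\sigma)\,dx=\int_\Omega\varphi f\cdot(u_j-u^\sigma)\,dx\\
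&\qquad-\int_\Omega A(\nabla u_j):\big((u_j-u^\sigma)\otimes\nabla\varphi\big)\,dx-\int_\Omega\varphi A(\nabla u^\sigma):\nabla(u_j-u^\sigma)\,dx .
\end{aligned}$$
The right-hand side tends to zero. By (0.3), together with Hölder's inequality if $p<2$, we obtain (b). In particular $u^\sigma$ is an approximable solution, and we may assume that $\nabla u_j\to\nabla u^\sigma$ almost everywhere.

The exponent $q=n(p-1)/(n-1)$ satisfies $p-1<q<p$. Since $s<s_0$, it also satisfies $(s+1)q<n$. Thus (6.3) bounds $\nabla u_j$ in $L^{q_1}(\Omega)$ for some $q_1>q$. Vitali's theorem gives (c), as well as the convergence $A(\nabla u_j)\to A(\nabla u^\sigma)$ in $L^1(\Omega)$. Hence $u^\sigma$ satisfies (0.1) in the sense of distributions.

It remains to prove that these solutions are distinct. For $a\ge0$ put
$$\mathcal N(x,a)=\big(|x|^{-s-1}+a\big)^{p-2}a^2.$$
By (5.3), (6.3) and Fatou's lemma,
$$\int_{B_{\varepsilon_0/2}}\mathcal N\big(x,|\nabla u^\sigma-\nabla v^\sigma|\big)\,dx<\infty.\tag{6.4}$$
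The function $\mathcal N$ is increasing in $a$ and satisfies $\mathcal N(x,2a)\le C\mathcal N(x,a)$. Therefore
$$\mathcal N(x,a+a')\le C\big(\mathcal N(x,a)+\mathcal N(x,a')\big).$$
If $u^\sigma=u^{\sigma'}$, then (6.4), applied to $\sigma$ and to $\sigma'$, gives
$$\int_{B_{\varepsilon_0/2}}\mathcal N\big(x,|\nabla v^\sigma-\nabla v^{\sigma'}|\big)\,dx<\infty.$$
By (5.3) we have $|\nabla v^\sigma-\nabla v^{\sigma'}|\le C|x|^{-s-1}$, so this integrand is comparable with the one in (5.4). Hence $\sigma=\sigma'$, and the theorem is proved. ∎

**Proof of Corollary 1.4.** After a translation we may assume that $0\in\Omega$. Let $g\in C_0^\infty(\Omega;\mathbb R^N)$, and let $\varphi_\varepsilon\in C_0^\infty(B_\varepsilon)$ take values in $[0,1]$ and be equal to one near the origin. For small $\varepsilon$, the datum
$$(1-\varphi_\varepsilon)g+\varphi_\varepsilon f_*$$
satisfies the assumptions of Theorem 1.3. By (1.8), it converges to $g$ in $L^m$ as $\varepsilon\to0$. This proves the density. By (a), a continuous extension of the solution operator would have to take all the values $u^\sigma$ at such a datum, which is impossible. ∎
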